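# Cutoff for anisotropic and two-neighbor bootstrap percolation

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $T$ be the time at which the origin becomes occupied in bootstrap percolation with small initial density $p$. Sharp threshold theorems give the first order of $\log T$. We prove that $T$ itself is concentrated: divided by its median, it tends to $1$ in probability. This holds for the anisotropic model studied by Duminil-Copin and van Enter, for the two-neighbor model in every dimension $d\ge2$, and for every critical model with finitely many stable directions that satisfies an all-or-nothing condition. For the first two, we also find the ratio of $T$ to the critical length up to a constant factor. The concentration comes from a second bootstrap percolation, performed by the critical droplets themselves.

## 1. Introduction

### 1.1. Statement of the theorem

Bootstrap percolation, introduced in [11], is a basic model of nucleation and metastability. Each site of $\mathbb Z^d$ is initially occupied with probability $p$, independently, and a local rule then adds occupied sites in discrete time. The central quantity is the time $T$ at which the origin becomes occupied.

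In the *two-neighbor model*, a site is added when two of its nearest neighbors are occupied. The order of $\log T$ was found in [1], its leading constant in [22, 5], and the order of the second term for $d=2$ in [20]. In the *anisotropic model* with parameter $k$, a site $x\in\mathbb Z^2$ is added when $k+1$ sites of
$$x+\{\pm e_1,\dots,\pm ke_1,\pm e_2\}$$
are occupied. The case $k=2$ was introduced in [18] and studied in [16]. For it, Duminil-Copin and van Enter [13] proved that $\log T\sim\frac1{12p}(\log\frac1p)^2$, and further terms were obtained in [14]. For general planar rules we refer to [10, 9, 15].

These results, like the comparison with local models in [21], leave $T$ undetermined within a diverging factor. The closest finer result is that of Balister, Bollobás and Smith [4], on the time needed to fill a whole square in the two-neighbor model. They determine it up to a constant factor, and asymptotically when the square is so large that long empty strips govern it.

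In the usual picture, $T$ is the time taken by the nearest critical droplet to reach the origin. Since critical droplets are nearly Poisson distributed, this predicts a nondegenerate limit law, with tail $e^{-cs^d}$. For supercritical threshold rules, Gravner and Griffeath [18] did obtain nondegenerate limit laws. We show that critical models behave differently.

Let $t_p$ be the median of $T$. Let $L_c$ be the least $n$ for which the torus $(\mathbb Z/n\mathbb Z)^d$ is eventually filled with probability at least $1/2$.

**Theorem 1.1.** *For the anisotropic model with any $k\ge1$, and for the two-neighbor model in any dimension $d\ge2$,*
$$T/t_p\xrightarrow{(P)}1\qquad\text{when }p\to0 .$$
*Moreover, in the two cases respectively,*
$$t_p\asymp\frac{L_c}{p^{(k+1)/2}(\log\frac1p)^{1/2}},\qquad t_p\asymp\frac{L_c}{p^{1/(d-1)}(\log\frac1p)^{(d-1)/d}} .$$

Thus the density of occupied sites jumps from $o(1)$ to $1-o(1)$ during a time interval of length $o(t_p)$.

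The first assertion is a case of a general theorem. An *update family* is a finite collection of finite nonempty sets $U\subset\mathbb Z^d\setminus\{0\}$, called rules. A site $x$ is added when $x+U$ is occupied for some rule $U$. A unit vector $u$ is *stable* if every rule contains a point $y$ with $u\cdot y\ge0$.

Write $K$ for the initial random set and $\Lambda_n=[-n,n)^d\cap\mathbb Z^d$. Let $\langle A\rangle_\Lambda$ be the final set obtained from $A$ when only sites of $\Lambda$ may be added. We call the family *invasive* if, for some $\gamma>0$, the following holds with probability tending to $1$, where $\ell=\lceil p^{-\gamma}\rceil$ and $\Lambda=\Lambda_{10\ell}$.

- **(I1)** $\langle (K\cap\Lambda)\cup\Lambda_\ell\rangle_\Lambda$ contains $\Lambda_{3\ell}$.
- **(I2)** For every $A\subset\Lambda^c$, the set $\langle (K\cap\Lambda)\cup A\rangle_\Lambda$ either contains $\Lambda_\ell$ or agrees with $\langle K\cap\Lambda\rangle_\Lambda$ on $\Lambda_\ell$.

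In words, a large occupied box grows, and influence from far away either changes nothing in the middle or fills it.

**Theorem 1.2.** *Consider an invasive update family on $\mathbb Z^d$, $d\ge2$, whose set $\mathcal S$ of stable directions is finite and meets every open hemisphere. Then $T/t_p\to1$ in probability when $p\to0$.*

No symmetry or balance condition is required.

### 1.2. Outline of the proof

Section 2 replaces the lattice model by a Poisson process of critical droplets, whose boundaries move with a deterministic speed $w(u)$ depending on the normal $u$. This motion is scale invariant, so increasing the time is the same as increasing the intensity of droplets.

Half-space speeds and the interaction of droplets go back, for such automata, to [18, 19]. Our concentration estimate for flat fronts adapts Kesten's martingale method [23], with the filtration used in [3, 2]. Passing from flat fronts to a nonconvex motion is also the strategy of [2].

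Section 3 exploits the fact that $w$ is small in stable directions and of order one away from them, a contrast also present in [4]. A single droplet grows slowly, but two droplets that touch fill their hull almost at once. The droplets therefore undergo a second bootstrap percolation, which nucleates while they still cover a vanishing fraction of space.

It follows that an occupied point causes, almost immediately, the occupation of a region much larger than the distance between droplets. If the threshold in the intensity were not sharp, Friedgut's junta theorem would provide many nearly independent points in that region, and this is impossible. This use of translations is in the spirit of [8].

Section 4 checks invasiveness for the models of Theorem 1.1 and estimates their speeds.

### 1.3. Notations

A set is *full* if all its sites are occupied. One step of the dynamics is denoted by $\Phi$, and the final set by $\langle A\rangle$. The integer $r$ bounds the norms of the elements of the rules. We write $B(x,a)$ for a closed Euclidean ball, $B_a=B(0,a)$, and
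$$H(u,a)=\{x:u\cdot x\le a\},\qquad \psi_E(u)=\max_{x\in E}u\cdot x.$$
Constants $c,C>0$ do not depend on $p$. A quantity is *polynomial* if it is at most $p^{-C}$. "With high probability" means with probability tending to $1$, and $p$ is always small.

Let $A\subset A'$, and let $x\notin A'$ be added in the evolution of $A'$. Unless $x\in\Phi(A)$, the rule used at $x$ contains an earlier site outside $A$. Iterating gives a *backward path* of distinct sites outside $A$, with steps of length at most $r$ and decreasing occupation times. It ends in $A'\setminus A$ or at an added site of $\Phi(A)\setminus A$.

Set
$$w_0(\xi)=\max\Big\{0,\ \max_U\min_{y\in U}(-\xi\cdot y)\Big\}.$$
In one step, a full half-space $H(u,a)$ fills $H(u,a+w_0(u))$. The function $w_0$ is linear on each of finitely many polyhedral cones and vanishes only on $\mathbb R_+\mathcal S$. Decomposing $\xi$ along the edges of its cone gives
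$$w_0(\xi)\ge c\operatorname{dist}(\xi,\mathbb R_+\mathcal S).\tag{1.1}$$

### 1.4. Probabilistic and analytic tools

Let $f$ be a Boolean function of finitely many independent bits of parameter $\pi\le1/2$, and let $I=\pi\sum_i\mathbb P(i\text{ is pivotal})$. If $f$ is increasing, Russo's formula reads $I=d\,\mathbb Ef/d\log\pi$. The *junta theorem* ([17]; see [24, Section 10.3]) states that, for $0<\delta<1$, there is a Boolean function $g$ of at most $\pi^{-C(I+1)/\delta}$ bits with $\mathbb P(f\ne g)\le\delta$.

Let $w:\mathbb R^d\to[0,\infty)$ be positively homogeneous of degree one and $\lambda$-Lipschitz. For a closed set $E$, let $\varphi$ be the viscosity solution of $\partial_t\varphi+w(\nabla\varphi)=0$ with initial value $\operatorname{dist}(\cdot,E)$. Put $S_t(E)=\{\varphi(\cdot,t)\le0\}$, and $S_t(\varnothing)=\varnothing$. We use the following standard properties: invariance of level sets [7], finite speed of propagation [12] and Hopf's formula [6].

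- **(F1)** $(S_t)$ is a semigroup that preserves inclusions and commutes with translations, and $S_{at}(aE)=aS_t(E)$ for $a>0$.
- **(F2)** $x\in S_t(E)$ if and only if $x\in S_t(E\cap B(x,\lambda t))$.
- **(F3)** $S_tH(u,a)=H(u,a+tw(u))$. For compact convex $E$,
$$S_t(E)=\{x:\ u\cdot x\le\psi_E(u)+tw(u)\text{ for all unit }u\}.$$

The convex set $W=S_1(\{0\})$ satisfies $E+tW\subset S_t(E)$ and $S_t(aW)=(a+t)W$.

## 2. Reduction to a continuous growth model

In this section the family satisfies the assumptions of Theorem 1.2.

### 2.1. Critical droplets

We need a variant of the merging procedures of [1, 10]. Let $Q\ni0$ be compact and convex. Every finite set can be split into *groups*, a group of $j$ points lying in a set $z+(2j-2)Q$, so that the *enlargements* $z+(2j-1)Q$ are disjoint.

To see this, start from singletons. If two enlargements share a point $y$, both lie in their Minkowski sum translated by $-y$. This is a translate of $(2j+2j'-2)Q$, so we can merge the two groups. Note that the first group with more than $m$ points, if there is one, has at most $2m$ points.

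A finite set is *$m$-sparse* if each cube of side $p^{-1/(2d)}$ contains at most $m$ of its points. By a union bound,
$$\mathbb P(K\cap\Lambda_n\text{ is not }m\text{-sparse})\le C_mn^dp^{m/2}.\tag{2.1}$$

**Lemma 2.1.** *Fix $m$. An $m$-sparse set $A$ splits into groups whose closures have diameter at most $Cm$ and are more than $2r$ apart. The union of these closures is $\langle A\rangle$.*

*Proof.* Use $Q=\bigcap_{u\in\mathcal S}H(u,r)$, which is compact and contains $B_r$. By sparsity, no group has more than $m$ points. The dynamics cannot leave a set $z+aQ$. Since the enlargements are disjoint, no site is within distance $r$ of two closures. $\square$

We call the origin *regular* at scale $L$ if the following two properties hold. Other sites are treated by translation.

- **(R1)** $\langle (K\cap\Lambda_{4L})\cup\Lambda_L\rangle_{\Lambda_{4L}}\supset\Lambda_{3L}$.
- **(R2)** If $A\subset\Lambda_L^c$ and $0\in\langle (K\cap\Lambda_L)\cup A\rangle_{\Lambda_L}\setminus\langle K\cap\Lambda_L\rangle_{\Lambda_L}$, then $\langle (K\cap\Lambda_{4L})\cup A\rangle_{\Lambda_{4L}}\supset\Lambda_{3L}$.

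We call it *critical* if $\Lambda_L\subset\langle K\cap\Lambda_{4L}\rangle_{\Lambda_{4L}}$. Let $\sigma$ be the probability of this event.

**Lemma 2.2.** *There is a polynomial $L$ such that the origin is irregular with probability at most $\sigma^2$, and $e^{-L}\le\sigma\le p^{N}$ for every fixed $N$.*

*Proof.* Put $n=\lceil(2\ell)^d/p\rceil$ and $L=100n\ell$. The *cells* are the sets $\Lambda_\ell+2\ell z$, and two cells are adjacent if their indices are at sup-distance one. A cell is *good* if the translates of (I1) and (I2) hold.

Goodness has finite range of dependence and probability tending to one. By the Peierls bound, with probability at least $1-e^{-n}$, all clusters formed by the bad cells meeting $\Lambda_{4L}$ have fewer than $n$ cells. Assume this.

An *island* is such a cluster together with the cells it separates from infinity. Its exterior boundary is connected [25]. Two islands are nested or nonadjacent, so every path of cells of diameter at least $n$ contains a *free* cell, that is, a cell in no island.

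*Claim.* Let $Z\supset K\cap\Lambda_{4L}$ be a set to which no site of $\Lambda_{4L}$ can be added. If $Z$ contains a free cell of $\Lambda_L$, then $Z\supset\Lambda_{3L}$.

Follow a path of cells meeting $\Lambda_{3L}$, starting from this cell. By (I1), the neighbors of a full good cell are full. Hence, when the path enters an island, its whole exterior boundary is full, being connected and good. The island is then full too. Otherwise, for an unstable direction $u$, a vacant site of the island minimizing $u\cdot x$ could be added. The claim follows by induction along the path.

The claim gives (R1). In the situation of (R2), a backward path outside $\langle K\cap\Lambda_L\rangle_{\Lambda_L}$ joins $0$ to $\Lambda_L^c$. It visits a free cell inside $\Lambda_{L/2}$. Apply (I2) to this cell, taking for $A$ the occupied sites outside its box. The cell is full, and the claim gives (R2).

The cell $\Lambda_\ell$ is free with high probability. So the event $\Lambda_L\subset\langle(K\cap\Lambda_{4L})\cup\Lambda_\ell\rangle_{\Lambda_{4L}}$, which is independent of $K\cap\Lambda_\ell$, has probability at least $1/2$. Thus
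$$\sigma\ge\tfrac12p^{(2\ell)^d}\ge e^{-n/2}.$$
The upper bound on $\sigma$ follows from (2.1) and Lemma 2.1. $\square$

Fix this $L$, and set
$$\Delta=(8L)^d,\qquad \bar K=\{x:\ x\in\langle K\cap(x+\Lambda_L)\rangle_{x+\Lambda_L}\}.$$
Then $K\subset\bar K\subset\Phi^\Delta(K)$, and $\mathbb P(0\in\bar K)\to0$ by Lemma 2.1. For a regular site $x$, and a process started from $K\cup A$ or $\bar K\cup A$, the following facts hold.

- **(a)** If $x+\Lambda_L$ is full, then $x+\Lambda_{3L}$ is full $\Delta$ steps later. In a regular region, a full box therefore spreads a distance $a$ within time $\Delta(1+a/L)$.
- **(b)** If $x\notin\bar K$ is occupied and $A$ misses $x+\Lambda_L$, then $x+\Lambda_{3L}$ is full $2\Delta$ steps later.
- **(c)** If $x$ is not critical, then $x\notin\Phi(\bar K)\setminus\bar K$ and $x+\Lambda_L\not\subset\bar K$.

Fact (a) is (R1). For (b), apply (R2) to the occupied sites outside $x+\Lambda_L$ in the process started from $K\cup A$, which lags by at most $\Delta$ steps. The first part of (c) is (R2) applied to the dynamics restricted to $x+\Lambda_{4L}$. The second is immediate from the definitions.

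### 2.2. Speed of a flat front

Put $h=\Delta^{12}$ and $\beta=3r\Delta^8$. Let $\mathcal E$ be the event that every site of $\Lambda_{h^2}$ is regular and not critical. On $\mathcal E\cap\{0\notin\bar K\}$ define
$$D(\xi)=\max_A\ \min_{y\in A}(-\xi\cdot y),$$
where $A$ ranges over the subsets of $B_{rh}\cap\mathbb Z^d$ with $0\in\Phi^h(\bar K\cup A)$. These subsets are nonempty by (c).

The function $D$ is homogeneous and $rh$-Lipschitz. For unit $u$, the origin is occupied at time $h$ starting from $\bar K\cup H(u,-a)$ if and only if $a\le D(u)$.

**Proposition 2.3.** *There is an event $\mathcal E'\subset\mathcal E$ with $\mathbb P(\mathcal E'^c)\le p^{-C}\sigma$ such that any two configurations in $\mathcal E'\cap\{0\notin\bar K\}$ satisfy $|D(u)-D'(u)|\le\beta$ for all unit $u$.*

*Proof.* Let $H$ be a half-space within distance $rh$ of the origin. Set $G_0=H\cap\mathbb Z^d$. Obtain $G_{s+1}$ from $G_s$ by adding each $x\notin\bar K$ for which some $x+U$ is contained in $G_s\cup\bar K$ but not in $\bar K$. Added sites are within distance $r$ of $G_s$, and the construction is monotone in $G_0$.

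Let $\zeta(H)$ be the first time $G_s$ meets $\Lambda_L$. Let $\tau(A)$ be the first time $\Lambda_L$ is full starting from $K\cup A$. Both times are capped at $\Delta h$.

Put $\hat G_s=G_s+\Lambda_{2L}$. Let $\mathcal F_s$ record $K$ on $\hat G_0,\dots,\hat G_s$, with $\mathcal F_{-1}$ trivial. The set $\hat G_s$ is $\mathcal F_{s-1}$-measurable, and $\tau(A)$ depends only on $K\setminus A$. Hence
$$\mathbb E[\tau(\hat G_s)\mid\mathcal F_s]=\mathbb E[\tau(\hat G_s)\mid\mathcal F_{s-1}].\tag{2.2}$$

Suppose that $\mathcal E$ occurs. Only sites well inside $\Lambda_{h^2}$ affect the times considered, so the following inclusions are needed only there. By (a), the caps are not reached. By (c), $O_s:=\Phi^s(G_0\cup\bar K)$ equals $G_s\cup\bar K$. By (a) and (b),
$$\hat G_s\cup K\subset O_{s+C\Delta},\qquad O_s\subset\Phi^\Delta(\hat G_s\cup K).$$
Since $\Lambda_L\not\subset\bar K$, the process $O_s$ fills $\Lambda_L$ at a time in $[\zeta,\zeta+C\Delta]$. Therefore the variable
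$$Y_s=\big(\zeta-s-\tau(\hat G_s)\big)\mathbf 1_{\{\zeta\ge s\}}$$
satisfies $|Y_s|\le C\Delta$ on $\mathcal E$. It always satisfies $|Y_s|\le2\Delta h$.

On $\{\zeta<s\}\in\mathcal F_{s-1}$, the value of $\zeta$ is known. By (2.2), the $s$-th increment of the martingale $\mathbb E[\zeta\mid\mathcal F_s]$ is thus
$$\mathbb E[Y_s\mid\mathcal F_s]-\mathbb E[Y_s\mid\mathcal F_{s-1}].$$
Split $Y_s=Y_s\mathbf 1_{\mathcal E}+Y_s\mathbf 1_{\mathcal E^c}$. The first part gives martingale increments bounded by $C\Delta$. The second gives increments of $L^1$ norm at most $4\Delta h\,\mathbb P(\mathcal E^c)$. The inequalities of Azuma and Markov yield
$$\mathbb P\big(|\zeta-\mathbb E\zeta|>\Delta^8\big)\le2\exp\Big(-\frac{c\Delta^{16}}{\Delta^3h}\Big)+C(\Delta h)^2\,\mathbb P(\mathcal E^c)\le p^{-C}\sigma .$$

The variable $\zeta(H)$ depends on $H$ only through $H\cap\Lambda_{h^2}$, and there are polynomially many such sets. Let $\mathcal E'$ be the event that $\mathcal E$ occurs and $|\zeta(H)-\mathbb E\zeta(H)|\le\Delta^8$ for all of them.

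Now compare two configurations. In the first, $H=H(u,-D(u))$ satisfies $\zeta(H)\le h$. The half-space $H'=H(u,-D(u)+\beta)$ contains $G_{3\Delta^8}$, so $\zeta(H')\le h-3\Delta^8$. In the second configuration we then have $\zeta(H')\le h-\Delta^8$, and $\Lambda_L$ is full by time $h$. Thus $D'(u)\ge D(u)-\beta$. The reverse inequality is symmetric. $\square$

A site is *typical* if the corresponding translate of $\mathcal E'$ occurs. Fix one configuration in $\mathcal E'\cap\{0\notin\bar K\}$ that is $m$-sparse in $\Lambda_{h^2}$, for a large constant $m$. We may also impose on it any further event of high probability. Define
$$w=D/h$$
for this configuration. This is a deterministic $r$-Lipschitz function. At each typical $x\notin\bar K$, the translate $D_x$ of $D$ satisfies
$$|D_x(u)-hw(u)|\le\beta .\tag{2.3}$$

**Lemma 2.4.** *For unit $u$ we have $w(u)\ge\max\{w_0(u),1/\Delta\}$. For $u\in\mathcal S$ we have $w(u)\le Cp^{1/(2d)}$.*

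*Proof.* The lower bounds follow from the definition of $w_0$ and from (a).

Let $u$ be stable. Follow a backward path outside $\bar K$, of at most $h$ steps, from $0$ to $H(u,-hw(u))$. At a site farther than $r$ from $\bar K$, stability lets us choose a step that does not decrease $u\cdot x$. The path is covered by $Chp^{1/(2d)}$ cubes of side $p^{-1/(2d)}$. By Lemma 2.1, each contains a bounded number of sites within distance $r$ of $\bar K$. Hence $hw(u)\le Chp^{1/(2d)}$. $\square$

### 2.3. Comparison of the two evolutions

Let $(S_t)$ be the motion with speed $w$. Divide the lattice into cubes of side $b=\lceil\sigma^{-1/(2d)}\rceil$. Call a cube *marked* if it contains $x+\Lambda_{4L}$ for some critical $x$. Cubes are marked independently, with a probability that we write as $1-e^{-\rho b^d}$. Then
$$c\sigma/\Delta\le\rho\le2\sigma.$$
We denote by $\Pi_\rho$ a Poisson process of intensity $\rho$ in $\mathbb R^d$.

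**Proposition 2.5.** *Fix $\varepsilon>0$, and suppose that $\sigma t^d$ and its inverse are polynomial. Then*
$$\mathbb P\big(0\in S_{(1-\varepsilon)t}(\Pi_\rho)\big)-o(1)\le\mathbb P(T\le t)\le\mathbb P\big(0\in S_{(1+\varepsilon)t}(\Pi_\rho)\big)+o(1).$$

*Proof.* By Lemma 2.2, $t$ exceeds every polynomial. With high probability, $0\notin\bar K$, all sites of $B_{4rt}$ are regular, and only polynomially many of them are atypical. Assume this.

Let $X$ be the set of critical sites in $B_{3rt}$. With high probability each of them marks its cube, since $\sigma t^dL/b\to0$. Couple $\Pi_\rho$ so that it meets exactly the marked cubes. As $w\ge1/\Delta$, moving the initial points by $\sqrt d\,b$ costs a time at most $\sqrt d\,b\Delta=o(t)$. By (F2), it suffices to compare the lattice process with $S_t(X)$.

Put $R=t/\Delta^3$. Since $h^2=o(R)$, the following holds whenever $|y-x|\ge R/2$ and $u=(y-x)/|y-x|$:
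$$|y'-z|\le u\cdot(y'-z)+1\qquad\text{for }z\in B(x,rh),\ y'\in B(y,rh).\tag{2.4}$$
Below, $j$ runs from $0$ to $\lceil t/h\rceil$. Note that $(\beta+1)t/h=o(R)$.

*The lattice process is not faster.* Let
$$N_j=\Phi^{jh}(\bar K\cap B_{rt})\setminus\bar K,\qquad E_j=S_{jh}(X+B_{2R}).$$
Set $R_0=2R$. To obtain $R_{j+1}$ from $R_j$, subtract $\beta+1$, and subtract a further $rh$ if $N_{j+1}\setminus N_j$ contains an atypical site. The latter happens polynomially often, so $R_j\ge R$ throughout. We show by induction that $N_j+B_{R_j}\subset E_j$.

Let $x\in N_{j+1}\setminus N_j$ and $|y-x|\le R_{j+1}$. A backward path and (c) show that $x$ is within distance $rh$ of $N_j\cup X$. So $y\in E_j$ if $|y-x|\le R_j-rh$, and this covers the case of an atypical $x$.

Otherwise take $u$ as in (2.4), and let $z$ maximize $u\cdot z$ on $N_j\cap B(x,rh)$. By (2.3),
$$u\cdot(x-z)\le D_x(u)\le hw(u)+\beta,$$
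so $u\cdot(y-z)\le R_j-1+hw(u)$. By (2.4), the ball $B(z,R_j)\subset E_j$ contains
$$B(y,rh)\cap H(u,\,u\cdot z+R_j-1).\tag{2.5}$$
Properties (F2) and (F3) give $y\in E_{j+1}$, which completes the induction.

Since $X+B_{2R}\subset S_{2R\Delta}(X)$, the inequality $T\le t$ implies $0\in S_{t+o(t)}(X)$.

*The lattice process is not slower.* Now put $E_j=S_{jh}(X\cap B_{rt})$ and $R_j=2R-j(\beta+1)$. By (a), both $\bar K$ and $E_0+B_{R_0}$ are full at time $\lceil\Delta R\rceil=o(t)$.

Suppose that $E_j+B_{R_j}$ is full. Let $x\in E_{j+1}$, and let $y$ be a vacant site with $|y-x|\le R_{j+1}$. Then $|y-x|>R_j-rh$. Take $u$ as in (2.4), and let $z$ maximize $u\cdot z$ on $E_j\cap B(x,rh)$. By (F2) and (F3), $u\cdot(x-z)\le hw(u)$, so
$$u\cdot(y-z)\le R_j-1+hw(u)-\beta .$$
The set (2.5) is full. If $y$ is typical, (2.3) shows that it is occupied $h$ steps later. If atypical sites of $E_{j+1}+B_{R_{j+1}}$ remain vacant, we wait $\Delta h$ more steps, which fills them by (a).

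Each atypical site causes at most one wait, so the total delay is polynomial. Thus $0\in S_t(X)$ implies $T\le t+o(t)$. Applying this with $(1-\varepsilon/2)t$ in place of $t$ finishes the proof. $\square$

## 3. Proof of Theorem 1.2

We first study the continuous model in normalized coordinates. Fix $C_0$ and let $V\to\infty$. Suppose that $w$ is $V^{C_0}$-Lipschitz and that
$$B_1\subset W\subset B_{C_0},\qquad w(u)\ge V\operatorname{dist}(u,\Sigma)\quad\text{for unit }u,\tag{3.1}$$
where $\Sigma$ is a set of at most $C_0$ unit vectors containing all $\pm e_i$.

Put $F(q)=\mathbb P(0\in S_1(\Pi_q))$. This function is continuous and increases from $0$ to $1$. Choose $q_c$ with $F(q_c)=1/2$. By (F1),
$$\mathbb P(0\in S_t(\Pi_q))=F(qt^d).\tag{3.2}$$

**Proposition 3.1.** *For every $\varepsilon\in(0,1)$, $F((1-\varepsilon)q_c)\to0$ and $F((1+\varepsilon)q_c)\to1$. Moreover,*
$$c(\log V)^{-(d-1)}\le q_c\le C(\log V)^{-1/4}.$$
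*If $\Sigma=\{\pm e_i\}$, then $q_c\asymp(\log V)^{-(d-1)}$.*

### 3.1. Merging of droplets

**Lemma 3.2.** *For small $q$ and all $a\ge1$,*
$$\mathbb P\big(0\in S_1(\Pi_q\cap B_a)\big)\le Cq+Ca^d\exp(-cq^{-1/(d-1)}).$$

*Proof.* Apply the merging procedure with $Q=W$. The enlargements are disjoint compact sets, and $S_t(sW)=(s+t)W$. Using (F2) over short time steps, we see that $S_1(\Pi_q\cap B_a)$ lies in the union of the enlargements.

A given ball of radius $Cj$ contains at least $j$ points with probability at most $(C_1qj^{d-1})^j$. Put $n=\lfloor(3C_1q)^{-1/(d-1)}\rfloor$. Summing over $j\le n$, the origin lies in the enlargement of a group of at most $n$ points with probability at most $Cq$.

If there is a larger group, the first one formed places $n$ points in a ball of radius $Cn$ centered at one of $Ca^d$ lattice sites. This has probability at most $Ca^d3^{-n}$. $\square$

The *hull* of a compact set is
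$$[E]=\{x:\ u\cdot x\le\psi_E(u)\text{ for all }u\in\Sigma\}.$$
It is convex and lies in the bounding box of $E$. The next lemma shows that hulls are filled quickly, even when elements of $\Sigma$ are very close to each other.

**Lemma 3.3.** *There is $\kappa=\kappa(d,C_0)$ with the following property for all large $s$. Let a compact convex set $E$ and a point $y$ lie in an axis-parallel cube of diameter $s$, with $\operatorname{dist}(y,E)\le1$. For $1\le a\le2$,*
$$S_{s^\kappa/V}\big((E+B_a)\cup B(y,3)\big)\supset[E\cup\{y\}]+B_{a-s^{-2d}}.$$

*Proof.* We first show that, for convex $E$ in the cube and $a\le2$,
$$S_{2s/V}(E+B_a)\supset[E+B_a]\supset[E]+B_a .\tag{3.3}$$
Let $x\in[E+B_a]$. Given $u$, take a nearest $v\in\Sigma$, and $z\in E+B_a$ with $v\cdot z\ge v\cdot x$. Then $u\cdot(x-z)\le2s|u-v|\le2sw(u)/V$, and (F3) applies.

Among the numbers $\delta=s^{-3d\cdot8^j}$, $0\le j\le C_0^2$, choose one such that no distance between elements of $\Sigma$ lies in $(\delta^2,\delta^{1/4})$. This is possible because these intervals are disjoint.

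*Claim.* Let $\operatorname{dist}(y,E)\le\delta$, $a\ge1/2$ and $a^+:=a+3s\delta^2\le2$. If $E+B_{a^+}$ and $B(y,a)$ are occupied, then $\operatorname{conv}(E\cup\{y\})+B_a$ is occupied within time $6s/(V\delta^2)$.

First fill $[E+B_{a^+}]$ using (3.3). Let $N=\lceil s\delta^{-5}\rceil$. Let $P_i$ be the image of $\operatorname{conv}(E\cup\{y\})$ under the homothety of center $y$ and ratio $i/N$. It suffices to pass from $P_i+B_a$ to $P_{i+1}+B_a$ in time $2\delta^3/V$.

Write a point of the second set outside the first as $x=z+a'u$, where $z$ is its projection on $P_i$ and $u$ is a unit vector. Then $a<a'\le a+\delta^5$.

*Case 1: $\operatorname{dist}(u,\Sigma)>\delta^2$.* For unit $v$ with $|v-u|\ge\delta^2/2$, we have $v\cdot(x-z)\le a'(1-\delta^4/8)\le a$. For the other $v$, we have $w(v)\ge V\delta^2/2$. By (F3), the occupied ball $B(z,a)$ reaches $x$ within time $2\delta^3/V$.

*Case 2: $\operatorname{dist}(u,\Sigma)\le\delta^2$.* Here we show that $x$ is already occupied. We have $u\cdot y<\psi_E(u)$. Otherwise $y$ would maximize the product with $u$ on $P_{i+1}$, giving $u\cdot x\le u\cdot y+a\le u\cdot z+a$, which contradicts $a'>a$.

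By the choice of $\delta$, each $v\in\Sigma$ satisfies $|v-u|\le2\delta^2$ or $|v-u|\ge\delta^{1/4}/2$. In the first case $v\cdot y\le\psi_E(v)+2s\delta^2$, so $v\cdot x\le\psi_E(v)+a^+$. In the second,
$$v\cdot x\le\psi_E(v)+\delta+a'(1-\delta^{1/2}/8)\le\psi_E(v)+a .$$
Thus $x\in[E+B_{a^+}]$, and the claim is proved.

To prove the lemma, move from the nearest point of $E$ to $y$ in $\lceil1/\delta\rceil$ steps, applying the claim each time. The required balls lie in $B(y,3)$. The total loss of radius is at most $6s\delta\le s^{-2d}$, and the total time is at most $12s/(V\delta^3)$. We finish with (3.3). $\square$

A *$q$-chain from $x$* is a finite sequence of points that starts at $x$, has steps of length at most $1/2$, and reaches distance $q^{-3}$ from $x$.

**Lemma 3.4.** *There is $c_0>0$ such that the following holds when $q\to0$ and $q^{-3}\le V^{c_0}$. For $|x|\le V^{c_0}$, with probability $1-o(1)$ uniformly in $x$, every $q$-chain $\Gamma$ from $x$ satisfies $0\in S_5(\Gamma\cup\Pi_q)$.*

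*Proof.* Stop the chain when it first reaches distance $q^{-3}$. Round all points to the grid $(4\sqrt d)^{-1}\mathbb Z^d$, which moves them by at most $1/8$. Call the rounded points of $\Pi_q$ *active*. Grid points are active independently, with probability at least $cq$. At time $4$, the balls of radius $3$ about all rounded points are occupied.

Let $\mathcal C=[-3V^{c_0},3V^{c_0}]^d$, and let $s$ be its diameter. Starting from the rounded $x$, repeatedly absorb a rounded point of $\mathcal C$ that is outside the current hull and within distance $1$ of it. There are at most $Cs^d$ steps.

By Lemma 3.3, started with $a=2$, the radius stays above $1$ and the steps take total time at most $Cs^{d+\kappa}/V$. This is less than $1$ if $c_0$ is small. The final hull $P$ is therefore occupied at time $5$. It contains the rounded chain, so its diameter $g$ is at least $q^{-3}/2$.

Suppose that $0\notin P$, and let $y$ be the point of $P$ nearest to $0$. Each sphere about $y$ of radius at most $g/(6\sqrt d)$ meets both $P$ and its complement. Since $d\ge2$, it meets $\partial P$. At such a boundary point there is an exterior open ball of radius $1/2$, contained in $\mathcal C\cap(P+B_1)\setminus P$. Taking radii that are multiples of $3$, we find $cg$ grid points in this set. None is active, since the procedure has stopped.

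The hull $P$ is determined by at most $C_0$ grid points within distance $g+1$ of $x$. By a union bound, the probability that any such hull exists is at most
$$\sum_{j\ge q^{-3}/3}(Cj)^{dC_0}e^{-cqj}=o(1).\qquad\square$$

### 3.2. Proof of Proposition 3.1

*Location of $q_c$.* The lower bound follows from (F2) and Lemma 3.2 with $a=V^{C_0}$.

For the upper bound, take $q=(\log V)^{-1/4}$ and two independent processes $\Pi_q,\Pi_q'$. A straight $q$-chain of active points of $\Pi'_q$ occurs at a given place with probability at least $(cq)^{Cq^{-3}}=V^{-o(1)}$. With high probability one occurs in $B_{V^{c_0}}$, and it is occupied at time $1$. Lemma 3.4, applied to $\Pi_q$, and (3.2) give $F(Cq)\to1$.

If $\Sigma=\{\pm e_i\}$, hulls are boxes and we can argue as in [1]. A cube of $j^d$ grid points grows to one of $(j+1)^d$ points if each of $d$ adjacent faces contains an active point. So the absorption procedure creates, by time $5$, a cube of side $q^{-3}$ at a given place with probability at least
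$$cq\prod_{j\ge1}\big(1-e^{-cqj^{d-1}}\big)^d\ge\exp\big(-Cq^{-1/(d-1)}\big).$$
For $q=C'(\log V)^{-(d-1)}$ with $C'$ large, this exceeds $V^{-c_0/2}$. Such a cube contains a $q$-chain, and we conclude as before.

*Occupation of distant points.* Fix $\varepsilon$ and $C_2$. Uniformly for $q\asymp q_c$, $t\in[1,2]$ and $|y|\le q^{-C_2}$, we claim that
$$\mathbb P\big(y\in S_t(\Pi_q),\ 0\notin S_{t+\varepsilon}(\Pi_q)\big)\to0 .\tag{3.4}$$
Dilate space and time by $5/\varepsilon$, and denote the new parameters by $q',t',y'$. Suppose that $y'\in S_{t'}(\Pi_{q'})$. Let $Z$ be the set of points that can be reached from $y'$ within $S_{t'}(\Pi_{q'})$ by steps of length at most $1/2$. Applying (F2) over short time steps gives $y'\in S_{t'}(\Pi_{q'}\cap Z)$.

By Lemma 3.2 and scaling, the case $Z\subset B(y',q'^{-3})$ has probability $o(1)$. In the other case $Z$ contains a $q'$-chain from $y'$. Since $1/q$ is at most a power of $\log V$, Lemma 3.4 applies and proves (3.4).

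*Sharpness.* Fix small $\varepsilon,\delta>0$, and put $\theta=(1+\varepsilon)(1+3\varepsilon)^d\le2$. We show that, for large $V$ and $q\in[q_c/2,q_c]$,
$$F(q)\ge\delta\quad\Longrightarrow\quad F(\theta q)\ge1-\delta .\tag{3.5}$$
Taking $q=q_c$ gives $F(\theta q_c)\ge1-\delta$. Taking $q=q_c/\theta$ gives $F(q_c/\theta)<\delta$, because $F(q_c)=1/2$. So (3.5) proves the proposition.

Let $\omega_q$ be $\Pi_q$ rounded to the grid $(\varepsilon/\sqrt d)\mathbb Z^d$. It is a Bernoulli configuration of parameter $\pi(q)\asymp q$, and
$$S_1(\Pi_q)\subset S_{1+\varepsilon}(\omega_q)\subset S_{1+2\varepsilon}(\Pi_q).$$
The indicator $f$ of $\{0\in S_{1+\varepsilon}(\omega)\}$ is increasing and depends on finitely many bits. By Russo's formula, $I\le2/\varepsilon$ at some $q'\in[q,(1+\varepsilon)q]$. At this intensity, $\mathbb Ef\ge\delta$.

Choose $n$ with $(1-\delta/2)^n\le\delta/4$. The junta theorem gives a Boolean function $g$ with $\mathbb P(f\ne g)\le\delta/(4n)$, depending on a set $J$ of at most $q^{-C(\varepsilon,\delta)}$ grid points.

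Choose grid points $y_1,\dots,y_n$ greedily so that the sets $J+y_i$ are disjoint. Each choice has to avoid at most $n|J|^2$ points, so we can ensure $|y_i|\le q^{-C_2}$. The corresponding translates of $g$ are independent and have mean at least $\delta/2$. Therefore
$$\mathbb P\big(y_i\in S_{1+2\varepsilon}(\Pi_{q'})\text{ for some }i\big)\ge1-\delta/2 .$$
By (3.4), $0\in S_{1+3\varepsilon}(\Pi_{q'})$ with probability at least $1-\delta$. Together with (3.2), this gives (3.5). $\square$

### 3.3. Return to the lattice

Let $w$ again be the speed of Section 2. By Lemma 2.4,
$$B_{1/\Delta}\subset W\subset B_{Cp^{1/(2d)}}.$$
Choose $z$ and a positive definite symmetric matrix $M$ with
$$z+MB_1\subset W\subset z+MB_{C_1}.\tag{3.6}$$
John's theorem allows $C_1=d$. Then $\|M\|\le Cp^{1/(2d)}$, $\|M^{-1}\|\le C\Delta$ and $|M^{-1}z|\le C_1$.

The motion $E\mapsto M^{-1}(S_t(ME)-tz)$ has speed
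$$w'(\xi)=w(M^{-1}\xi)-M^{-1}z\cdot\xi .$$
Its shape lies between $B_1$ and $B_{C_1}$, so $w'\ge1$ on unit vectors. Let $\Sigma$ consist of the directions of $M\mathcal S$ and the vectors $\pm e_i$. By (1.1),
$$(1+C_1)w'(u)\ge w(M^{-1}u)\ge c\|M\|^{-1}\operatorname{dist}(u,\Sigma).$$
The Lipschitz constant of $w'$ is polynomial. So Proposition 3.1 applies with $V=cp^{-1/(2d)}$.

By translation invariance and (3.2),
$$\mathbb P(0\in S_t(\Pi_\rho))=F(\rho\,t^d\det M).$$
Define $t^*$ by
$$\rho\,(t^*)^d\det M=q_c .\tag{3.7}$$
Both $\sigma(t^*)^d$ and its inverse are polynomial. Propositions 2.5 and 3.1 show that $T/t^*\to1$ in probability. In particular $t_p\sim t^*$, and Theorem 1.2 is proved. $\square$

## 4. Proof of Theorem 1.1

For both models, $\mathcal S=\{\pm e_i\}$. The anisotropic model with $k=1$ is the planar two-neighbor model.

### 4.1. Invasiveness

**Proposition 4.1.** *The two-neighbor models and the anisotropic models are invasive.*

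*Proof.* In (I2), write $Z=\langle(K\cap\Lambda)\cup A\rangle_\Lambda$. If $Z$ differs from $\langle K\cap\Lambda\rangle_\Lambda$ on $\Lambda_\ell$, then a backward path in $Z$ joins $\Lambda_\ell$ to $\Lambda^c$.

*The two-neighbor model.* Take $\gamma=2$. With high probability, every axis-parallel segment of $\ell$ sites in $\Lambda$ meets $K$. A full segment of this length then fills each adjacent parallel segment, hence a slab, and then all of $\Lambda$. This gives (I1).

The connected components of $Z\cap\Lambda$ are boxes. The one containing the backward path has a side of length at least $\ell$, which gives (I2).

*The anisotropic model with $k\ge2$.* Take $\gamma=k+1$. With high probability:

- $K\cap\Lambda$ is $m$-sparse, for a suitable constant $m$;
- every horizontal segment of $\ell$ sites in $\Lambda$ contains $k$ consecutive sites of $K$;
- every vertical segment of $\ell$ sites in $\Lambda$ meets $K$.

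A full rectangle of width at least $k$, with one side at least $\ell$, then fills $\Lambda$ row by row and column by column. This gives (I1).

A *run* is a maximal subset of a row of $Z\cap\Lambda$ whose successive sites are at distance at most $k$. It is *solid* if it contains $k$ consecutive sites.

A solid run is an interval, since a hole next to a block of $k$ sites would have $k+1$ occupied neighbors. Two vertically adjacent solid runs have the same endpoints, since otherwise one could be extended. Thus solid runs stack into rectangles, and every other occupied site of $\Lambda$ neighboring such a rectangle lies in a nonsolid run.

*Claim.* Every site $x$ of a nonsolid run is within distance $10k$ of $K\cup\Lambda^c$.

Suppose that it is not.

*Case 1: $k=2$.* The sites of the run are spaced two apart. The site $x$ has an earlier horizontal neighbor, say $x_1=x+2e_1$. Since $x$ is later than $x_1$, the sites $x_2=x_1+2e_1$ and $x_1\pm e_2$ are all earlier than $x_1$. Likewise $x_2\pm e_2$ are earlier than $x_2$.

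The run of $x_1+e_2$ and $x_2+e_2$ is not solid, for otherwise $x_1+e_1$ would have three occupied neighbors. Neither of these two sites was helped by the site below it, so each needed both of its horizontal neighbors at distance two. Each is thus earlier than the other, which is absurd.

*Case 2: $k\ge3$.* Identify the row with $\mathbb Z$ and $x$ with $0$. A first site to be occupied in $[-k,k]$ has an earlier horizontal neighbor, say to the left of $-k$. Up to that time, follow the rightmost occupied site to the left of $-k$.

It crosses the interval $[-10k,-2k]$, and each new position is occupied without help from the right. It therefore has at least $k-1$ occupied neighbors on its left, so the jumps have length one or two. As the run is not solid, one of the first $k$ jumps in this interval has length two, say from $y$ to $y+2$.

Then $y-k+2,\dots,y$ are occupied, and $y+1$ must stay vacant. The next jump has length one, since a jump of length two would need $y+1$. Now $y+1$ has $k+1$ occupied neighbors, a contradiction. The claim is proved.

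Suppose that all rectangles meeting $\Lambda_{5\ell}$ have both sides less than $\ell$. Let $K'$ be the set of sites within distance $10k$ of $K\cap\Lambda$. By the claim, each of these rectangles is filled with outside help from $K'$ only. Hence $Z\cap\Lambda_{5\ell}\subset\langle K'\rangle$.

The set $K'$ is $m'$-sparse for a constant $m'$, so Lemma 2.1 excludes the backward path. Thus, when the path exists, some rectangle has a side at least $\ell$ and $Z\supset\Lambda$. This proves (I2). $\square$

The first assertion of Theorem 1.1 now follows from Theorem 1.2.

### 4.2. Order of the median

Set $\alpha_2=k$ in the anisotropic model, and $\alpha_i=1$ in all other cases. Put $v_i=p^{\alpha_i/(d-1)}$.

**Lemma 4.2.** *The configuration defining $w$ can be chosen so that $w(\pm e_i)\asymp v_i$ for all $i$.*

*Proof.* By symmetry, it suffices to show that $D(e_i)\asymp v_ih$ with high probability. We call the $i$-th coordinate the height.

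*Lower bound.* Start with a full half-space at height $-a$. In each layer $j=0,-1,\dots,-a+1$, choose a block of $\alpha_i$ consecutive sites of $K$. Take its transverse position $x_j$ as close as possible to $x_{j+1}$, where $x_1=0$. The distances $|x_j-x_{j+1}|_1$ are independent and identically distributed, with second moment at most $Cv_i^{-2}$.

Each block spreads through its layer at unit speed wherever the layers below are occupied. By induction, the site of layer $j$ at transverse position $x$ is occupied by time
$$(j+a)+\sum_{-a<n<j}|x_n-x_{n+1}|_1+|x-x_j|_1 .$$
For $a=\lfloor cv_ih\rfloor$, Chebyshev's inequality shows that the origin is occupied by time $h$ with high probability.

*Upper bound.* Assume $\mathcal E$, sparsity in $\Lambda_{h^2}$ and $0\notin\bar K$. Follow a backward path as in Lemma 2.4.

An added site has at least $\alpha_i$ earlier neighbors that are not lower than it. So the path need descend only at sites with $\alpha_i$ neighbors in $\bar K$. These neighbors lie in the closure of one group of Lemma 2.1. That group contains at least $\alpha_i$ sites of $K$, since smaller groups do not grow.

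If the path descends next to $J$ distinct groups, its total descent is at most $CJ$. Hence $D(e_i)\le CJ$, and the total ascent is also at most $CJ$.

Record the site of the first descent at each group. The increments of this sequence have total size at most $CJ$ in the height and $Ch$ in the other coordinates. There are at most $(Ch/J)^{(d-1)J}$ such sequences. For each, the required disjoint sets of initial sites are present with probability at most $(Cp^{\alpha_i})^J$. The sum over $J\ge C'v_ih$ tends to zero when $C'$ is large. $\square$

Let $e=\pm e_i$ be an axis direction nearest to the unit vector $u$. The Lipschitz bound, Lemma 4.2 and (1.1) give
$$w(u)\ge\max\{cv_i-r|u-e|,\ c|u-e|\}\ge c'\sum_jv_j|u_j| .$$
So (3.6) holds with $z=0$, $M=c\operatorname{diag}(v_1,\dots,v_d)$ and a constant $C_1$. With this choice $\Sigma=\{\pm e_i\}$. Proposition 3.1 and (3.7) yield
$$\rho\,t_p^d\prod_iv_i\asymp\Big(\log\frac1p\Big)^{-(d-1)}.\tag{4.1}$$

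It remains to identify $\rho$. Consider a torus of side $n$. If $n\le p^{-1/(2d)}$, it is empty with high probability. For larger $n\le h^2$, the proof of Lemma 2.1 shows that with high probability it is not filled.

If $h^2<n\le C\rho^{-1/d}$, all its sites are regular with high probability. By (a) and (c), it is then filled exactly when it contains a critical site. Counting marked cubes, this has probability $1-e^{-\rho n^d}+o(1)$. Indeed, the expected number of critical sites not accounted for by complete cubes is at most $C\sigma(n^dL/b+n^{d-1}b)=o(1)$.

Thus $\rho L_c^d\to\log2$. Substituting in (4.1) completes the proof of Theorem 1.1. $\square$

**Remark 4.3.** By (4.1), critical droplets growing separately would cover only a fraction of order $(\log\frac1p)^{-(d-1)}$ of space at time $t_p$. The origin is therefore typically reached through the merging of droplets. Note also that the transition in the size of the torus is not sharp, whereas the transition in time is.

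**Remark 4.4.** Theorem 1.2 does not cover families with infinitely many stable directions, such as the Duarte model or the three-neighbor model on $\mathbb Z^3$. Nor does it cover families that can grow on a sublattice without filling the rest, for which (I2) fails. We also leave open whether the ratios in the second assertion of Theorem 1.1 converge.
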